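\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Fp{\mathbb F_p}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cP{\mathcal P}
\def\D{\mathbf D}
\def\B{\mathrm B}
\def\Sm{\mathrm{Sm}}
\def\Loc{\mathrm{Loc}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\Ker{\mathrm{Ker}}
\def\perf{\mathrm{perf}}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\ot{\otimes^{\mathbf L}}
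\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\title{Smashing ideals over perfect schemes and the failure of spatiality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the frame of smashing ideals of a rigidly-compactly generated tensor triangulated category need not be spatial. Over every field there is a commutative local algebra whose derived category has a continuum of smashing ideals and only one prime smashing ideal. On the positive side, we classify the smashing ideals over every quasi-compact quasi-separated perfect scheme of finite valuative dimension: they correspond to the open subsets of its Berkovich space that are invariant under rescaling. In particular, a perfect polynomial ring has a spatial frame exactly when it has finitely many variables. We give applications to pure-injective modules and to perfectoid rings.
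\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a quasi-compact and quasi-separated scheme. A quasi-coherent module on $X$ is a compatible family of modules over the rings of sections of the affine opens, that is, a cartesian module in the sense of Estrada and Virili \cite{EV}. This suggests testing purity on each affine open. The resulting local, or \emph{geometric}, purity is described in \cite{EV} by means of locally flat functors, and it is studied further in \cite{PS}.

In the derived category $\D(X)$, purity and functor categories govern localization. A localizing tensor ideal is \emph{smashing} if its localization functor preserves coproducts, and Krause \cite{Kr} showed that such an ideal is determined by its local pure-injective objects. Using the functor category, Balmer, Krause and Stevenson \cite{BKS} proved that the smashing ideals of any rigidly-compactly generated tensor triangulated category form a \emph{frame}: a complete lattice in which finite meets distribute over arbitrary joins. We denote this frame by $\Sm(X)$ for the category $\D(X)$, and by $\Sm(R)$ when $X=\Spec R$.

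The basic question about such a frame is whether it is \emph{spatial}, that is, whether smashing ideals are classified by the open subsets of a topological space. Balchin and Stevenson \cite{BaSt} developed a theory of supports under this hypothesis, and observed that the natural way of proving it, through indecomposable pure-injective objects, breaks down. G\'omez, Medina-B\'arcenas, Stevenson, Villarreal and Zald\'{\i}var-Corichi \cite{GMSVZ} then carried geometric purity over to tensor triangulated categories as a new approach to the problem. Aoki \cite{Ao} has non-spatial examples among categories of sheaves, but these lie outside the rigidly-compactly generated setting. Our first result answers the question in the negative, already for affine schemes.

\medskip\par\noindent
{\bf Theorem.} {\em Over every field there is a commutative local algebra $R$, with nil maximal ideal, such that $\Sm(R)$ contains a chain isomorphic to the real interval $[0,1]$ and has exactly one prime element. In particular, $\Sm(R)$ is not spatial.}
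\begin{proof}See Theorem \ref{one_point}.\end{proof}

Here $\Spec R$ is a single point, so geometric and ordinary purity coincide. The obstruction to spatiality is therefore not one of gluing.

We turn to classification. For a Noetherian ring, Neeman \cite{Ne} identified the smashing ideals with the specialization-closed subsets of the spectrum; all of them are generated by compact objects. Keller \cite{Ke} showed that an idempotent ideal can produce a smashing ideal which is not generated in this way. The principal classification in the presence of such ideals is due to Bazzoni and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{BzS}, and concerns valuation domains.

We give a classification in arbitrary finite dimension for \emph{perfect} schemes, that is, $\Fp$-schemes whose Frobenius is an isomorphism. The answer is a space from non-Archimedean geometry. For $X=\Spec R$, let $\B(X)$ be the compact space of multiplicative ultrametric seminorms $|\cdot|\colon R\to[0,1]$. For general $X$ these spaces are glued together. The group $\mathbb R_{>0}$ acts on $\B(X)$ by $|\cdot|\mapsto|\cdot|^s$.

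\medskip\par\noindent
{\bf Classification Theorem.} {\em Let $X$ be a quasi-compact quasi-separated perfect scheme whose local rings have finite valuative dimension. Then $\Sm(X)$ is isomorphic to the frame of $\mathbb R_{>0}$-invariant open subsets of $\B(X)$.}
\begin{proof}See Theorem \ref{classification}.\end{proof}

The hypothesis holds for the perfection of any Noetherian $\Fp$-scheme, and for the absolute integral closure of any Noetherian domain of characteristic $p$. It cannot be omitted, and the two theorems meet in the following statement.

\medskip\par\noindent
{\bf Corollary.} {\em Let $k$ be a perfect field of characteristic $p$. The frame $\Sm(k[x_i^{1/p^\infty}:i\in I])$ is spatial if and only if $I$ is finite.}
\begin{proof}See Corollary \ref{dichotomy}.\end{proof}

The classification also passes to mixed characteristic. For instance, the Berkovich space of a perfectoid polydisc can be recovered from the smashing ideals of its ring of integral functions (Corollary \ref{perfectoid} and Example \ref{polydisc}).

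Let us indicate what we take from elsewhere. The passage from idempotent ideals to smashing ideals belongs to almost ring theory, and appears without flatness assumptions in the work of Hebestreit and Scholze \cite{HS}. We include a short proof, so that the counterexample uses only the formal properties of smashing ideals. The classification relies on the rank one case of \cite{BzS} and on descent results of Bhatt and Scholze \cite{BhS} and of Elmanto, Hoyois, Iwasa and Kelly \cite{EHIK}; these are stated in Subsection \ref{quoted}. The use of products of valuation rings and the reduction to rank one follow ideas of \cite{BhS,BM}. Clausen and Scholze \cite{CS} represent closed subsets of Berkovich spectra by idempotent algebras in their analytic geometry. In our case the modules carry no topology.

\section{Preliminaries: Smashing ideals and idempotent ideals}

All rings are commutative and all schemes are quasi-compact and quasi-separated. By $\D(X)$ we mean the derived category of complexes with quasi-coherent cohomology. We write $\Loc(M)$ for the localizing subcategory generated by $M$. In $\D(R)$ every localizing subcategory is a tensor ideal.

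\subsection{The frame of smashing ideals}\label{generalities}

We recall some standard facts from \cite{BF,BKS}. Smashing ideals $\cS$ of $\D(X)$ correspond bijectively to isomorphism classes of triangles
$$e_\cS\longrightarrow\cO_X\longrightarrow f_\cS\longrightarrow e_\cS[1]\qquad\text{with }\ e_\cS\ot f_\cS=0.$$
The ideal $\cS=\Ker(f_\cS\ot-)$ is generated by $e_\cS$ as a localizing tensor ideal. Its right orthogonal, the class of \emph{$\cS$-local} objects, is $\cS^\perp=\Ker(e_\cS\ot-)$. This class determines $\cS$ and is closed under products and coproducts. We have $\cS\subseteq\cT$ if and only if $e_\cS\ot f_\cT=0$. In the frame $\Sm(X)$,
$$e_{\cS\wedge\cT}=e_\cS\ot e_\cT\qquad\text{and}\qquad\Big(\bigvee_i\cS_i\Big)^\perp=\bigcap_i\cS_i^\perp .$$
Pulling back the triangle along $\phi\colon Y\to X$ gives a map $\phi^*\colon\Sm(X)\to\Sm(Y)$. It is a frame homomorphism, that is, it preserves finite meets and all joins. If $\phi$ comes from a ring homomorphism $R\to R'$, a complex of $R'$-modules is $\phi^*\cS$-local exactly when it is $\cS$-local over $R$.

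An element $\cP$ of a frame is \emph{prime} if it is not the top element, and $\cS\wedge\cT\leq\cP$ implies $\cS\leq\cP$ or $\cT\leq\cP$. A frame is spatial if and only if each element is the meet of the primes above it. By distributivity, a maximal proper element is prime.

\subsection{Idempotent ideals}

\begin{lemma}[compare \cite{HS}]\label{idem}
For every ideal $J=J^2$ of a ring $R$ there is a smashing ideal $\cS_J$ with
$$\cS_J^\perp=\{M\in\D(R): J\,H^*(M)=0\}.$$
Moreover $\cS_{JJ'}=\cS_J\wedge\cS_{J'}$ and $\cS_{\sum J_i}=\bigvee\cS_{J_i}$, and $\cS_J\subseteq\cS_{J'}$ if and only if $J\subseteq J'$.
\end{lemma}
\begin{proof}
Call a flat module $N$ \emph{adapted} to $J$ if $N=JN$ and $N$ surjects onto $J$. Such modules exist. Take a surjection $\pi\colon P\to J$ with $P$ free. As $\pi(JP)=J$, there is $u\colon P\to JP\subseteq P$ with $\pi u=\pi$, and the colimit of $P\xrightarrow{u}P\xrightarrow{u}\cdots$ is adapted. If $N$ is adapted, then $N\otimes_RL=0$ is equivalent to $JL=0$, for any module $L$. By flatness,
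\begin{equation}\label{adapted}
N\ot M=0\iff J\,H^*(M)=0 .
\end{equation}

Let $C$ be the cone of $N\to J\subseteq R$. Let $f$ be the homotopy colimit of $R\to C\to C\ot C\to\cdots$, where each map is obtained by tensoring with $R\to C$, and let $e$ be the fibre of $R\to f$. The fibres of the transition maps are the complexes $C^{\otimes n}\ot N$, so $e\in\Loc(N)$. The morphism $R\to C$ is killed by $J$, hence so are all the transition maps, and hence so is $H^*(f)$. By \eqref{adapted}, $N\ot f=0$, and thus $e\ot f=0$. We obtain a smashing ideal $\cS_J=\Loc(e)=\Ker(f\ot-)$. It contains $N$, so it equals $\Loc(N)$. Therefore $\cS_J^\perp=\Ker(e\ot-)=\Ker(N\ot-)$, as required.

If $N$ and $N'$ are adapted to $J$ and $J'$, then $N\otimes N'$ is adapted to $JJ'$ and $\Loc(N\otimes N')=\Loc(e\ot e')$. This proves the formula for meets. The formula for joins is clear from the local objects. Finally, $R/J'$ is $\cS_J$-local exactly when $J\subseteq J'$, which gives the last assertion.
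\end{proof}

\subsection{Perfect rings and valuation rings}\label{quoted}

This subsection is not needed in Section \ref{sec_example}. Perfect rings are reduced, and they are stable under products, localizations, quotients by radical ideals, and tensor products over perfect rings. A radical ideal of a perfect ring is idempotent, since $a=(a^{1/p})^p$.

The \emph{valuative dimension} of $R$ is the supremum of the ranks of the valuation rings $V$ with $R/\p\subseteq V\subseteq\kappa(\p)$, where $\p$ ranges over $\Spec R$. It equals the Krull dimension for Noetherian rings, and it does not increase under localizations or integral extensions (see \cite[\S2.3]{EHIK}).

A contravariant functor from $R$-schemes to the derived $\infty$-category of Abelian groups is a \emph{finitary cdh sheaf} if it sends the empty scheme to $0$, Nisnevich squares and finitely presented abstract blow-up squares to homotopy pullbacks, and cofiltered limits with affine transition maps to colimits. We use the following three results.

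\begin{theorem}[{\cite[Lemma 3.16, Theorem 4.1, Lemma 4.6]{BhS}}]\label{bhatt_scholze}
Let $R$ be a perfect ring.
\begin{enumerate}[\rm(1)]
\item If $A$ and $A'$ are perfect $R$-algebras, then $\mathrm{Tor}^R_i(A,A')=0$ for $i>0$.
\item The functor $Y\mapsto\mathrm R\Gamma(Y_\perf,\cO)$ on $R$-schemes, where $Y_\perf$ is the perfection of $Y$, is a finitary cdh sheaf.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[\S2.4]{EHIK}}]\label{ehik}
Let $R$ have finite valuative dimension. A finitary cdh sheaf on $R$-schemes which vanishes on the spectra of all valuation rings over $R$ vanishes on $\Spec R$.
\end{theorem}

This is the hypercompleteness of the cdh $\infty$-topos, combined with the fact that Henselian valuation rings give a conservative family of points.

\begin{theorem}[{\cite[Theorems 3.10 and 5.23]{BzS}}]\label{rank_one}
Let $V$ be a valuation ring of rank one with idempotent maximal ideal, fraction field $K$ and residue field $k$. Then $\D(V)$ has exactly five smashing ideals, with $f_\cS$ equal to $V$, $K\times k$, $K$, $k$ and $0$.
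\end{theorem}

\section{A frame with only one point}\label{sec_example}

The idea is to write $0$, for each $n$, as a product of $n$ idempotent ideals, each of which contains a large part of the maximal ideal. A prime has to choose one factor for each $n$, and any such choice of factors will generate the whole maximal ideal.

\subsection{A monoid algebra}

Fix a field $k$ and let $\Sigma$ be the Cantor set. Let $G$ be the $\Q$-vector space of the functions on $\Sigma^\N$ of the form
$$g(\sigma_1,\sigma_2,\dots)=\sum_i g_i(\sigma_i),$$
where the $g_i\colon\Sigma\to\Q$ are locally constant and almost all zero. The $g_i$ are determined by $g$ up to constants with sum zero. For $I\subseteq\N$ we may therefore define
$$m_I(g)=\sum_{i\in I}\max g_i+\sum_{i\notin I}\min g_i .$$
This number increases with $I$, from $m_\emptyset(g)=\min g$ to $m_\N(g)=\max g$. Comparing the summands one at a time, we get
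\begin{equation}\label{super}
m_{I\cup I'}(g+g')\geq m_I(g)+m_{I'}(g')\qquad\text{whenever } I\cap I'=\emptyset .
\end{equation}

\begin{definition}\label{def_A}
Let $A$ be the $k$-algebra of the monoid $\{0\}\cup\{g\in G:\min g>0\}$, with basis $t^g$. Let $\m$ be the maximal ideal spanned by the $t^g$ with $g\neq0$. For $\emptyset\neq I\subseteq\N$ and a real number $c\geq0$, let $J(I,c)\subseteq\m$ be the span of the $t^g$ with $m_I(g)>c$.
\end{definition}

Since $G$ is torsion-free, $A$ is a domain. If $k$ is perfect of characteristic $p$, then $A$ is perfect. Regarding positive rationals $q$ as constant functions, we have $\m=\bigcup_{q>0}t^qA$. Hence $\m$ is flat and idempotent. Each $J(I,c)$ is an ideal, by \eqref{super} with $I'=\emptyset$.

\begin{lemma}\label{ideals}
Put $J=J(\N,1)$. Then:
\begin{enumerate}[\rm(1)]
\item each $J(I,c)$ is idempotent;
\item $J(\{1\},1/n)\cdots J(\{n\},1/n)\subseteq J$ for all $n\geq1$;
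\item $\sum_{n\geq1}J(\{i_n\},1/n)=\m$ for every sequence of indices $(i_n)$;
\item for a positive rational $q$, we have $t^q\in J(I,c)$ if and only if $q>c$. In particular $J\neq\m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $t^g\in J(I,c)$. Choose a rational $\varepsilon$ with $0<\varepsilon<\min g$ and $m_I(g)-\varepsilon>c$, and choose $i_0\in I$. By moving constants into the summand of index $i_0$, we can write
$$g=\varepsilon+\sum_ig_i,\qquad g_i\geq0\ \text{ for all } i,\qquad\min g_i=0\ \text{ for } i\neq i_0 .$$
Then $\sum_{i\in I}\max g_i=m_I(g)-\varepsilon>c$. The set on which $g_i$ attains its maximum is open and non-empty, so it has at least two points. Choose a clopen $U_i\subseteq\Sigma$ which separates two of them, and put
$$g'=\frac\varepsilon2+\sum_ig_i\cdot1_{U_i},\qquad g''=\frac\varepsilon2+\sum_ig_i\cdot1_{\Sigma\setminus U_i}.$$
Both functions are strictly positive, and both $m_I(g')$ and $m_I(g'')$ are at least $\sum_{i\in I}\max g_i>c$. Thus $t^g=t^{g'}t^{g''}\in J(I,c)^2$.

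(2) If $m_{\{i\}}(g^{(i)})>1/n$ for $i=1,\dots,n$, then \eqref{super} gives $m_{\{1,\dots,n\}}(\sum_ig^{(i)})>1$. A fortiori $m_\N(\sum_ig^{(i)})>1$.

(3) If $t^g\in\m$, then $m_{\{i_n\}}(g)\geq\min g>1/n$ for large $n$.

(4) This holds because $m_I(q)=q$.
\end{proof}

\subsection{The failure of spatiality}

Let $R=A/J$ and $\n=\m/J$. Explicitly, $R$ has a basis consisting of $1$ and the $t^g$ with $g\in G$ and $0<g\leq1$ everywhere. The product $t^gt^{g'}$ is $t^{g+g'}$ if $g+g'\leq1$ everywhere, and is $0$ otherwise. Every $t^g$ with $g\neq 0$ is nilpotent, so $R$ is local with nil maximal ideal $\n$.

\begin{theorem}\label{one_point}
The frame $\Sm(R)$ contains a chain isomorphic to $[0,1]$, and its only prime element is $\cS_\n$. In particular, it is not spatial.
\end{theorem}
\begin{proof}
By Lemma \ref{ideals}(1) and (4), the ideals $J(\N,c)R$, for $0\leq c\leq1$, form a strictly decreasing chain of idempotent ideals. Lemma \ref{idem} turns it into the required chain in $\Sm(R)$.

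Next we show that $\cS_\n$ is a maximal proper smashing ideal. Since $\m$ is flat and idempotent, it is adapted to itself and $\m\ot_Ak=0$. So the triangle of $\cS_\m\in\Sm(A)$ is $\m\to A\to k$. By the description of local objects, $\cS_\n$ is the pullback of $\cS_\m$, whence $f_{\cS_\n}=k\ot_AR$. Now $J=J^2\subseteq\m J$ and $\m$ is flat, so $\m\ot_AJ\to J$ is an isomorphism. Thus $k\ot_AJ=0$ and $f_{\cS_\n}=k$. If $\cT\supseteq\cS_\n$, then $f_\cT\cong f_\cT\ot_Rk$ is a coproduct of shifts of $k$. Either it is zero and $\cT=\D(R)$, or $\cT=\Ker(k\ot_R-)=\cS_\n$. So $\cS_\n$ is maximal, and therefore prime.

Finally, let $\cP$ be any prime. Write $\cS_{i,n}$ for the smashing ideal attached to the idempotent ideal $J(\{i\},1/n)R$. By Lemmas \ref{idem} and \ref{ideals}(2),
$$\cS_{1,n}\wedge\dots\wedge\cS_{n,n}=0\subseteq\cP .$$
Hence for every $n$ there is an $i_n$ with $\cS_{i_n,n}\subseteq\cP$. By Lemmas \ref{idem} and \ref{ideals}(3), $\cS_\n=\bigvee_n\cS_{i_n,n}\subseteq\cP$, and so $\cP=\cS_\n$. As $\cS_\n\neq0$, the zero ideal is not a meet of primes.
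\end{proof}

Nilpotent elements are not needed for spatiality to fail:

\begin{proposition}\label{infinite}
Let $k$ be a perfect field of characteristic $p$ and let $P=k[x_i^{1/p^\infty}:i\in I]$ with $I$ infinite. Then $\Sm(P)$ is not spatial.
\end{proposition}
\begin{proof}
The $k$-algebra $A$ is perfect and countably generated, so there is a surjection $\pi\colon P\to A$. Its kernel is radical, hence idempotent. It follows that the preimage of an idempotent ideal of $A$ is idempotent. The relations (2) and (3) of Lemma \ref{ideals} remain true for the preimages. As in the last paragraph of the previous proof, every prime of $\Sm(P)$ containing $\cS_{\pi^{-1}(J)}$ contains the strictly larger ideal $\cS_{\pi^{-1}(\m)}$.
\end{proof}

\section{The classification theorem}

Throughout this section $X$ is a perfect scheme. Its dimension is arbitrary until Subsection \ref{sub_detect}.

\subsection{The Berkovich space}

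The following space is the Berkovich spectrum for the trivial norm \cite{Be}, in the global form used by Thuillier \cite{Th}.

\begin{definition}
A point $v$ of $\B(X)$ consists of a point $x\in X$, a possibly trivial non-Archimedean absolute value $|\cdot|_v$ on $\kappa(x)$, with valuation ring $V_v$, and a morphism $\iota_v\colon\Spec V_v\to X$ extending $\Spec\kappa(x)\to X$.
\end{definition}

Each $V_v$ is a perfect valuation ring of rank at most one. For $X=\Spec R$ we get the set $\B(R)$ of multiplicative ultrametric seminorms $R\to[0,1]$ with $|0|=0$ and $|1|=1$. It is closed in $[0,1]^R$, hence compact Hausdorff. The space $\B(R[1/a])$ is the closed subspace $\{|a|=1\}$ of $\B(R)$. In general, a finite affine cover $X=\bigcup U_i$ gives $\B(X)=\bigcup\B(U_i)$, and we glue the $\B(U_i)$ along the closed subspaces $\B(U_i\cap U_j)$. So a subset of $\B(X)$ is open if and only if its trace on each $\B(U_i)$ is open. We write $\Omega(X)$ for the frame of $\mathbb R_{>0}$-invariant open subsets of $\B(X)$. It is the topology of the orbit space, and so it is spatial.

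\begin{lemma}\label{basis}
For $X=\Spec R$, every member of $\Omega(X)$ is a union of finite intersections of sets $\{|a|<|b|\}$, with $a,b\in R$.
\end{lemma}
\begin{proof}
Put $\ell_a=-\log|a|\colon\B(R)\to[0,\infty]$. Taking powers of $a$ and $b$, we see that each set $\{\ell_a>r\ell_b\}$, with $r$ a positive rational, has the form in the statement. Let $v\in U\in\Omega(X)$. There are a finite set $E\subseteq R$, containing $0$ and $1$, and neighbourhoods $O_a$ of $\ell_a(v)$, such that $w\in U$ whenever $\ell_a(w)\in O_a$ for all $a\in E$.

Suppose that $0<\ell_c(v)<\infty$ for some $c\in E$. After rescaling we may assume $\ell_c(v)=1$. By invariance, $U$ contains every $w$ such that
$$\ell_1(w)<\ell_c(w)<\ell_0(w)\qquad\text{and}\qquad\ell_a(w)/\ell_c(w)\in O_a\ \text{ for all }a\in E .$$
Shrink each $O_a$ to a neighbourhood of the form $[0,s)$, $(r,s)$ or $(r,\infty]$, with $r,s$ positive rationals. The displayed conditions then define a finite intersection of the required form, which contains $v$.

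Otherwise $E=E_0\sqcup E_\infty$, according to whether $\ell_a(v)$ is $0$ or $\infty$, and both parts are non-empty. Choose an integer $N\geq 1$ with $[0,1/N)\subseteq O_a$ for $a\in E_0$, and $(N,\infty]\subseteq O_b$ for $b\in E_\infty$. The point $v$ satisfies the inequalities
$$\ell_b>N^2\ell_a\qquad(a\in E_0,\ b\in E_\infty).$$
If $w$ satisfies them, there is $s\in\mathbb R_{>0}$ with $s\max_{a\in E_0}\ell_a(w)<1/N$ and $s\min_{b\in E_\infty}\ell_b(w)>N$. So a rescaling of $w$ lies in $U$, and hence $w\in U$.
\end{proof}

\subsection{The support of a smashing ideal}

\begin{definition}
The \emph{support} of $\cS\in\Sm(X)$ is $\supp\cS=\{v\in\B(X):\iota_v^*\cS\neq0\}$.
\end{definition}

In the affine case, $v\notin\supp\cS$ means that $V_v$ is $\cS$-local. A morphism $\phi\colon Y\to X$ of perfect schemes induces a map $\B(\phi)\colon\B(Y)\to\B(X)$. If it sends $w$ to $v$, then $V_v\to V_w$ is a local inclusion of valuation rings, hence faithfully flat. Therefore
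\begin{equation}\label{pullback}
\supp\phi^*\cS=\B(\phi)^{-1}(\supp\cS).
\end{equation}

\begin{lemma}\label{val_case}
If $V$ is a perfect valuation ring of rank at most one, then $\supp\colon\Sm(V)\to\Omega(\Spec V)$ is an isomorphism of frames, and $0$ is prime in $\Sm(V)$.
\end{lemma}
\begin{proof}
For a field, $\B(V)$ is a point and $\Sm(V)$ has two elements. In rank one, $\B(V)=\{|\cdot|^s:s\in[0,\infty]\}$. Here $s=0$ is the trivial absolute value of the fraction field $K$, and $s=\infty$ is that of the residue field $k$. The five smashing ideals of Theorem \ref{rank_one} have supports $\emptyset$, $(0,\infty)$, $(0,\infty]$, $[0,\infty)$ and $[0,\infty]$, respectively. These are all the invariant open sets, and the inclusions on the two sides agree. The second ideal is the least non-zero one, so $0$ is prime.
\end{proof}

\begin{proposition}\label{open}
The support is a frame homomorphism $\Sm(X)\to\Omega(X)$.
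\end{proposition}
\begin{proof}
Each $\iota_v^*$ is a frame homomorphism, and $0$ is prime in $\Sm(V_v)$. Hence $\supp$ takes joins to unions and finite meets to intersections. Supports are invariant, since rescaling does not change $\iota_v$.

To prove that they are open, we may assume by \eqref{pullback} that $X=\Spec R$. Let $Z$ be the complement of $\supp\cS$ and consider the perfect $R$-algebra $W=\prod_{v\in Z}V_v$. It is a product of $\cS$-local objects, so it is $\cS$-local. Thus the pullback of $\cS$ to $W$ is zero, and by \eqref{pullback} the image of $\B(W)\to\B(R)$ is contained in $Z$. The projections $W\to V_v$ show that the image is all of $Z$. Since $\B(W)$ is compact, $Z$ is closed.
\end{proof}

\subsection{Realizing open sets}

All the smashing ideals that we need come from one example in two variables.

\begin{lemma}\label{basic}
Let $R$ be a perfect ring and $a,b\in R$. There is a smashing ideal of $\D(R)$ with support $\{|a|<|b|\}$.
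\end{lemma}
\begin{proof}
By \eqref{pullback} we may assume that $R=\Fp[a^{1/p^\infty},b^{1/p^\infty}]$, with $a$ and $b$ variables. Let $F\subseteq R[1/a]$ be the span of $1$ and the monomials
$$a^ib^j,\qquad i,j\in\Z[1/p],\quad j\geq0,\quad i+j>0 .$$
This is a perfect ring containing $R$. A homomorphism from $F$ to a field is determined by its restriction to $R$. This is clear if $a$ has non-zero image. If $a$ maps to zero, so do all the displayed monomials, as each has a power divisible by $a$ in $F$. The ring $F\otimes_RF$ is perfect, hence reduced, and it follows that the two maps $F\to F\otimes_RF$ agree. So $R\to F$ is a ring epimorphism, and $F\ot_RF\cong F$ by Theorem \ref{bhatt_scholze}(1). Thus there is a smashing ideal $\cS$ with $f_\cS=F$.

A point $v$ lies outside $\supp\cS$ exactly when the ring epimorphism $V_v\to F\ot_RV_v=F\otimes_RV_v$ is an isomorphism. This happens exactly when it has a retraction, that is, when $R\to V_v$ extends to $F$. If an extension exists, then $b=a^{1-\varepsilon}(a^{\varepsilon-1}b)$ gives $|b|_v\leq|a|_v^{1-\varepsilon}$ for all $\varepsilon\in\Z[1/p]\cap(0,1)$, and so $|b|_v\leq|a|_v$. Conversely, suppose that $|b|_v\leq|a|_v$. If $|a|_v\neq0$, we extend by $a^ib^j\mapsto a^{i+j}(b/a)^j$. If $|a|_v=0$, we send all the displayed monomials to zero.
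\end{proof}

\begin{proposition}\label{onto}
The homomorphism $\supp\colon\Sm(X)\to\Omega(X)$ is surjective.
\end{proposition}
\begin{proof}
For affine $X$, combine Proposition \ref{open} with Lemmas \ref{basis} and \ref{basic}. In general, let $O\in\Omega(X)$ and take a finite affine cover $j_i\colon U_i\to X$. Choose $\cT_i\in\Sm(U_i)$ with support $O\cap\B(U_i)$. By the projection formula, $\mathrm Rj_{i*}f_{\cT_i}$ defines a smashing ideal $\cS_i$ of $\D(X)$. It restricts to $\cT_i$ and contains the smashing ideal of all complexes vanishing on $U_i$. The latter has support $\B(X)\setminus\B(U_i)$, because its pullback along $\iota_v$ consists of the complexes vanishing on $\iota_v^{-1}(U_i)$. So $\supp\cS_i=O\cup(\B(X)\setminus\B(U_i))$, and $\bigwedge_i\cS_i$ has support $O$.
\end{proof}

\subsection{The Classification Theorem}\label{sub_detect}

The dimension hypothesis enters only through the next result, which applies to arbitrary unbounded complexes.

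\begin{proposition}\label{detect}
Suppose that the local rings of $X$ have finite valuative dimension. If $M\in\D(X)$ and $\mathrm L\iota_v^*M=0$ for all $v\in\B(X)$, then $M=0$.
\end{proposition}
\begin{proof}
Passing to stalks, we may assume that $X=\Spec R$, with $R$ of finite valuative dimension.

We claim that $M\ot_RV=0$ for every perfect valuation ring $V$ over $R$. Let $\p$ be the kernel of $R\to V$. The map factors through $V\cap\kappa(\p)$, which has finite rank. So it is enough to treat rings $V$ of finite rank, and we use induction on the rank. In rank at most one, $R\to V$ factors through some $V_v$. In higher rank, choose a prime $\q$ of $V$ which is neither zero nor maximal. In the exact sequence
$$0\to V\to V_\q\oplus V/\q\to\kappa(\q)\to0,$$
the rings $V_\q$, $V/\q$ and $\kappa(\q)$ are perfect valuation rings of smaller rank. The claim follows.

Now put $\mathcal F(Y)=M\ot_R\mathrm R\Gamma(Y_\perf,\cO)$ for an $R$-scheme $Y$. The functor $M\ot_R-$ preserves homotopy pullbacks and colimits, so $\mathcal F$ is a finitary cdh sheaf by Theorem \ref{bhatt_scholze}(2). For any valuation ring $V$ over $R$, the claim gives $\mathcal F(\Spec V)=M\ot_RV_\perf=0$. By Theorem \ref{ehik}, $M=\mathcal F(\Spec R)=0$.
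\end{proof}

\begin{theorem}\label{classification}
Let $X$ be a perfect scheme whose local rings have finite valuative dimension. Then
$$\supp\colon\Sm(X)\longrightarrow\Omega(X)$$
is an isomorphism of frames.
\end{theorem}
\begin{proof}
By Propositions \ref{open} and \ref{onto}, it remains to prove that $\supp\cS\subseteq\supp\cT$ implies $\cS\subseteq\cT$. Let $v\in\B(X)$. By \eqref{pullback}, $\supp\iota_v^*\cS\subseteq\supp\iota_v^*\cT$ in $\B(V_v)$. Lemma \ref{val_case} gives $\iota_v^*\cS\subseteq\iota_v^*\cT$, that is, $\mathrm L\iota_v^*(e_\cS\ot f_\cT)=0$. As this holds for all $v$, Proposition \ref{detect} gives $e_\cS\ot f_\cT=0$.
\end{proof}

\begin{corollary}\label{dichotomy}
Let $k$ be a perfect field of characteristic $p$. Then $\Sm(k[x_i^{1/p^\infty}:i\in I])$ is spatial if and only if $I$ is finite.
\end{corollary}
\begin{proof}
For finite $I$ the ring is the perfection of a Noetherian ring, and Theorem \ref{classification} applies. For infinite $I$ use Proposition \ref{infinite}.
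\end{proof}

\section{Pure-injective objects and perfectoid rings}

\subsection{Primes from pure-injective objects}

For $E\in\D(R)$, let $\cP(E)$ be the largest smashing ideal for which $E$ is local. It exists by the formula for joins in Subsection \ref{generalities}. The approach to spatiality through purity asks for enough pure-injective objects $E$ with $\cP(E)$ prime. Over the ring of Theorem \ref{one_point}, $\cP(E)$ is prime only when $E$ is a non-zero coproduct of shifts of $k$. In finite dimension, on the other hand, there is an explicit supply.

\begin{corollary}
Let $R$ be a perfect ring whose local rings have finite valuative dimension. For $v\in\B(R)$ consider the pure-injective module $E_v=\Hom_\Z(V_v,\Q/\Z)$.
\begin{enumerate}[\rm(1)]
\item Each $\cP(E_v)$ is prime, and every smashing ideal is a meet of ideals $\cP(E_v)$.
\item An ideal of $R$ is idempotent if and only if it is radical.
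\end{enumerate}
\end{corollary}
\begin{proof}
(1) We have $\RHom_R(e_\cS,E_v)\cong\Hom_\Z(e_\cS\ot_RV_v,\Q/\Z)$. So $\cS\subseteq\cP(E_v)$ if and only if $v\notin\supp\cS$. Thus $\cP(E_v)$ is prime by Proposition \ref{open}. The meet of the $\cP(E_v)$ with $v\notin\supp\cS$ contains $\cS$ and has the same support, so it equals $\cS$.

(2) Let $J$ be idempotent. Then $\supp\cS_J=\{v:JV_v\neq0\}$, and this set does not change when $J$ is replaced by the idempotent ideal $\sqrt J$. Theorem \ref{classification} and Lemma \ref{idem} give $J=\sqrt J$. The converse holds in every perfect ring.
\end{proof}

\subsection{Perfectoid rings}

For $\varpi\in R$, let $\Gamma_\varpi=\Ker(R[1/\varpi]\ot_R-)$ be the smashing ideal of $\varpi$-power torsion complexes.

\begin{lemma}\label{thick}
Let $\varpi$ be a non-zero-divisor in any ring $R$, and let $C=R/\varpi$. Pullback is an isomorphism from the frame of smashing ideals contained in $\Gamma_\varpi$ onto $\Sm(C)$.
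\end{lemma}
\begin{proof}
The functor $-\ot_RC$ kills no non-zero object of $\Gamma_\varpi$. Applying this to $e_\cS\ot f_{\cS'}$ shows that pullback reflects inclusions between smashing ideals contained in $\Gamma_\varpi$.

For surjectivity let $\cT\in\Sm(C)$, and let $\cS\subseteq\Gamma_\varpi$ be the localizing subcategory of $\D(R)$ generated by $e_\cT$. Since $\RHom_R(C,M)\cong M\ot_RC[-1]$, adjunction gives
$$\cS^\perp=\{M\in\D(R):M\ot_RC\in\cT^\perp\}.$$
This class is closed under coproducts, so $\cS$ is smashing. To see that it pulls back to $\cT$, we must show that $N\in\D(C)$ lies in $\cT^\perp$ if and only if $N\ot_RC$ does.

Consider the dg algebra $Q=C\ot_RC$. There is a triangle $C[1]\to Q\to C$ of dg $Q$-modules, so $Q$ and $C$ generate the same localizing subcategory of $\D(Q)$. The functor $N\ot_C-\colon\D(Q)\to\D(C)$, where the tensor product uses the first factor of $Q$ and the result is a module over the second, preserves triangles and coproducts. It takes $Q$ to $N\ot_RC$ and $C$ to $N$. Hence $\Loc(N\ot_RC)=\Loc(N)$. Since $\cT^\perp$ is localizing, we are done.
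\end{proof}

\begin{corollary}\label{perfectoid}
Let $R$ be a perfect ring whose local rings have finite valuative dimension, and let $\varpi\in R$ be a non-zero-divisor. Let $R'$ be any ring with a non-zero-divisor $\pi$ such that $R'/\pi\cong R/\varpi$. The following frames are isomorphic:
\begin{enumerate}[\rm(1)]
\item the smashing ideals of $\D(R')$ contained in $\Gamma_\pi$;
\item $\Sm(R/\varpi)$;
\item the invariant open subsets of $\{v\in\B(R):|\varpi|_v<1\}$.
\end{enumerate}
Let $J\subseteq R/\varpi$ be the ideal generated by the elements $\varpi^{1/p^n}$. The smashing ideals contained in $\cS_J$ correspond to the open subsets of the compact Hausdorff space $\{v\in\B(R):|\varpi|_v=1/2\}$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{thick} to $R'$ and to $R$, and then use Theorem \ref{classification}, noting that $\supp\Gamma_\varpi=\{|\varpi|<1\}$. The ideal $\cS_J$ corresponds to $\{0<|\varpi|<1\}$. Rescaling identifies this set with $\{|\varpi|=1/2\}\times\mathbb R_{>0}$.
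\end{proof}

\begin{example}\label{polydisc}
Take $R'=\cO_{\mathbb C_p}\langle T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}\rangle$ and $\pi=p$. The corollary applies with $R=\cO_{\mathbb C_p^\flat}[T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}]$, which has valuative dimension $n+1$, and $\varpi=p^\flat$. The compact space in the statement is the Berkovich closed unit polydisc of dimension $n$ over $\mathbb C_p^\flat$. Its open subsets therefore classify the smashing ideals of $\D(R'/p)$ contained in $\cS_J$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ao} K.~Aoki, \emph{The smashing spectrum of sheaves}, preprint, 2024.

\bibitem{BaSt} S.~Balchin and G.~Stevenson, \emph{Big categories, big spectra}, arXiv:2109.11934.

\bibitem{BF} P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. Lond. Math. Soc. 102 (2011), 1161--1185.

\bibitem{BKS} P.~Balmer, H.~Krause and G.~Stevenson, \emph{The frame of smashing tensor-ideals}, Math. Proc. Cambridge Philos. Soc. 168 (2020), 323--343.

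\bibitem{BzS} S.~Bazzoni and J.~\v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Smashing localizations of rings of weak global dimension at most one}, Adv. Math. 305 (2017), 351--401.

\bibitem{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021), 1899--1988.

\bibitem{BhS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017), 329--423.

\bibitem{CS} D.~Clausen and P.~Scholze, \emph{Condensed mathematics and complex geometry}, lecture notes, 2022.

\bibitem{EHIK} E.~Elmanto, M.~Hoyois, R.~Iwasa and S.~Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. 379 (2021), 1011--1045.

\bibitem{EV} S.~Estrada and S.~Virili, \emph{Cartesian modules over representations of small categories}, Adv. Math. 310 (2017), 557--609.

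\bibitem{GMSVZ} J.~O.~G\'omez, M.~Medina-B\'arcenas, G.~Stevenson, B.~Villarreal and \'A.~Zald\'{\i}var-Corichi, \emph{Geometric purity and the frame of smashing ideals}, arXiv:2601.20744.

\bibitem{HS} F.~Hebestreit and P.~Scholze, \emph{A note on higher almost ring theory}, arXiv:2409.01940.

\bibitem{Ke} B.~Keller, \emph{A remark on the generalized smashing conjecture}, Manuscripta Math. 84 (1994), 193--198.

\bibitem{Kr} H.~Krause, \emph{Smashing subcategories and the telescope conjecture -- an algebraic approach}, Invent. Math. 139 (2000), 99--133.

\bibitem{Ne} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992), 519--532.

\bibitem{PS} M.~Prest and A.~Sl\'avik, \emph{Purity in categories of sheaves}, Math. Z. 297 (2021), 429--451.

\bibitem{Th} A.~Thuillier, \emph{G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne}, Manuscripta Math. 123 (2007), 381--451.

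\end{thebibliography}
\end{document}
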